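\documentclass[11pt]{amsart}
\usepackage[height=8.5in,width=6in,centering]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ci}{\mathcal C^\infty}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sH}{\mathsf H}
\newcommand{\Ohr}{\Omega_{\mathrm{hrel}}}
\newcommand{\Obr}{\Omega_{\mathrm{brel}}}
\newcommand{\IO}{I\underline{\Omega}}
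\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\DR}{\operatorname{DR}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}

\title[Hochschild homology of compact group actions]{Brylinski's conjecture and the Hochschild homology of compact group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brylinski's conjecture identifies the Hochschild homology of $\Ci(M)\rtimes G$, for a compact Lie group $G$, with the basic relative forms on the loop space. Pflaum, Posthuma and Tang proved it for the circle. We show that it holds for all $G$-manifolds if and only if the identity component of $G$ is a torus. For every other $G$ it fails already in degree zero. For an arbitrary action we compute the graded pieces of the stalks of Hochschild homology in terms of intersection Du Bois complexes. As an application, we prove the conjecture for the conjugation action of any compact Lie group.
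\end{abstract}

\maketitle

\section*{Introduction}

Differential forms on a manifold $M$ can be recovered from the algebra $\Ci(M)$ as its Hochschild homology \cite{Co}. When a compact Lie group $G$ acts on $M$, the corresponding algebra is the smooth crossed product $\Ci(M)\rtimes G$, and one asks which geometric objects its Hochschild classes are. By the work of Pflaum, Posthuma and Tang \cite{PPT}, this question is also the local form of the same question for any proper Lie groupoid.

Brylinski \cite{Br1,Br2} proposed an answer in terms of the loop space
\[
\Lambda_0=\{(h,x)\in G\times M\mid hx=x\}.
\]
A \emph{basic relative form} is a smooth $G$-invariant family of forms on the fixed point manifolds $M^h$, each horizontal for the centralizer of $h$. There is a natural map
\[
\Phi:HH_\bullet\big(\Ci(M)\rtimes G\big)\longrightarrow\Obr^\bullet(\Lambda_0).
\]
The assertion that $\Phi$ is bijective is the main conjecture of \cite{PPT}. We call it the \emph{basic version}. Conjecture 5.6 of \cite{PPT} is a stronger \emph{horizontal version}, in which no invariants are taken. The conjecture is established there for finite groups, for actions with one isotropy type, and for $G=S^1$. We know of no later progress. Our first result contains these three cases, and all torus actions.

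\medskip\noindent\textbf{Theorem \ref{thm:toral}.} \textit{Suppose that for every $p\in M$ the commutator algebra $[\fg_p,\fg_p]$ of the isotropy Lie algebra acts trivially on the normal space to the orbit. Then both versions of Brylinski's conjecture hold for $M$.}\medskip

Some hypothesis is needed. The conjecture fails for $SO(3)$ acting on triples of traceless symmetric $3\times3$ matrices, and this example settles the question for every group.

\medskip\noindent\textbf{Theorem \ref{thm:dichotomy}.} \textit{Either version of the conjecture holds for all $G$-manifolds if and only if the identity component $G^0$ is a torus. If it is not, there is a $G$-manifold for which $\Phi$ is not injective in degree $0$ and not surjective in degree $1$. In degree $0$ the two sides are not even isomorphic as $\Ci(M)^G$-modules.}\medskip

It remains to say what the Hochschild homology is in general. It is the space of global sections of a fine sheaf on the inertia space $\Lambda_0/G$. For $(g,p)\in\Lambda_0$, let $H$ be the centralizer of $g$ in $G_p$, and let $W$ be the $g$-fixed part of the normal space at $p$. The stalk at $[g,p]$ has a filtration $\Fil^q$ by order of vanishing in the group direction, and these filtrations together detect every Hochschild class.

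\medskip\noindent\textbf{Theorem \ref{thm:general}.} \textit{For any compact group action, the stalk in degree $k$ satisfies}
\[
\Fil^q/\Fil^{q+1}\cong\cE_W^H\otimes_{\C[W]^H}\bigoplus_{\fa}\ \bigoplus_{r+j+c_\fa=q}\Big(\mathbb H^r\big(Y_\fa,\IO^{k+r}\big)\otimes S^j\fa^*\otimes\varepsilon_\fa\Big)^{N_H(\fa)}.
\]

Here $\cE_W$ is the ring of smooth germs at $0\in W$, and $\fa$ runs over the conjugacy classes of Cartan subalgebras of the isotropy algebras of $W$. The variety $Y_\fa$ is the complexified quotient of $W^\fa$ by the centralizer of $\fa$, and $\IO^\bullet$ denotes its intersection Du Bois complexes. The shift $c_\fa$ and the sign $\varepsilon_\fa$ are given in \eqref{eq:data}. We deduce in Theorem \ref{thm:conj} that the basic version holds for every compact group acting on itself by conjugation.

Our local model is the Cartan complex with only its contraction differential, which was used for equivariant cyclic homology by Block and Getzler \cite{BG}. The first two theorems are proved from it by elementary means. The third rests on the cohomological integrality theorem of Bu, Davison, Ib\'a\~nez N\'u\~nez, Kinjo and P\u adurariu \cite{BDIKP}; see also \cite{He,HK}. Our contribution there is the comparison of that theorem with smooth Hochschild homology. The formula describes the graded pieces, and not the extensions between them. Through \cite{PPT}, our results apply stalk by stalk to proper Lie groupoids; see Corollary \ref{cor:groupoid}.

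\section{Relative forms and the equivariant Hochschild complex}

Throughout, $G$ is a compact Lie group acting on a manifold $M$. Functions and forms are complex valued. Numbered references to \cite{PPT} are to the preprint of September 2020.

\subsection{Two notions of relative form}
A \emph{relative form} is a local smooth section $\omega$ of $\mathrm{pr}_2^*\bigwedge^kT^*M$ over $G\times M$. There are two ways to restrict it to $\Lambda_0$ \cite[Sec.~4]{PPT}.

The first is to form the family $\omega_h=\omega(h,\cdot)|_{M^h}$. A family is \emph{smooth} if it arises locally in this way. It is \emph{horizontal} if $i_{\eta_M}\omega_h=0$ for all $\eta$ in the centralizer $\fg^h$. We write $\Ohr^k$ for the sheaf of smooth horizontal families, and $\Obr^k(\Lambda_0)$ for its $G$-invariant global sections.

The second is to take the class of $\omega$ modulo the differential ideal $\mathcal I$ generated by the functions vanishing on $\Lambda_0$, the differential being taken along $M$. These classes are the \emph{Grauert--Grothendieck forms}. Such a class is horizontal if it has local representatives with $i_{\eta_M}\omega=0$ at all points of $\Lambda_0$, for all $\eta\in\fg$. There is a surjection $\Theta$ from Grauert--Grothendieck forms to smooth families, and it preserves horizontality.

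We work with families. We will check that Theorems \ref{thm:toral} and \ref{thm:dichotomy} hold for Grauert--Grothendieck forms as well.

\subsection{The conjecture}
For $O\subset G\times M$ open, put $\mathscr C_k(O)=\Ci(O\times M^k)$, with differential
\begin{multline*}
bF(h,x_0,\dots,x_{k-1})=\sum_{i=0}^{k-1}(-1)^iF(h,x_0,\dots,x_i,x_i,\dots,x_{k-1})\\
+(-1)^kF(h,x_0,\dots,x_{k-1},hx_0).
\end{multline*}
This is a $G$-equivariant complex of sheaves of $\Ci_{G\times M}$-modules. Let $\mathscr H_k$ be its homology sheaves. Taking sections is exact on such modules, so $\mathscr H_k(O)=H_k(\mathscr C_\bullet(O))$. By a theorem of Brylinski (see \cite{BG} and \cite[Prop.~5.1, Rem.~5.2]{PPT}),
\begin{equation}\label{eq:HH}
HH_k\big(\Ci(M)\rtimes G\big)\cong H_k\big(\mathscr C_\bullet(G\times M)^G\big).
\end{equation}
Averaging over $G$ makes this a direct summand of $\mathscr H_k(G\times M)$. By Lemma \ref{lem:koszul}, $\mathscr H_k$ is supported on $\Lambda_0$.

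Put $\Phi(f_0\otimes\dots\otimes f_k)=f_0\,df_1\wedge\dots\wedge df_k$. This relative form vanishes at the points of $\Lambda_0$ if the chain is a boundary. If the chain is a cycle, then by Lemma \ref{lem:koszul} it agrees along $\Lambda_0$, in a chart, with a form $\omega$ satisfying $i_{x-hx}\omega=0$. Differentiating along $e^{t\eta}h$ gives $i_{\eta_M}\omega=0$ on $\Lambda_0$, as in \cite[Prop.~5.4]{PPT}. We obtain a map
\[
\Phi:\mathscr H_k\longrightarrow\Ohr^k,
\]
which factors through the horizontal Grauert--Grothendieck forms. The horizontal version of the conjecture says that this map is bijective on global sections, or equivalently on stalks. By averaging, it implies the basic version.

\section{The linear model at a point of the loop space}\label{sec:model}

Fix $(g,p)\in\Lambda_0$. Let $K=G_p$, let $N$ be the normal space to the orbit at $p$, and put
\[
H=Z_K(g),\qquad W=N^g.
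\]
Identify a neighborhood of the orbit of $p$ with $G\times_KN$. For $\xi\in\fh$ put $W^\xi=\{w\in W\mid\xi w=0\}$.

Let $\Sigma$ be a small invariant neighborhood of the zero section of $G\times_H(\fh\times W)$. Let $\mathscr K_k$ be the sheaf of smooth sections of the associated bundle over $\Sigma$ with fiber $\bigwedge^kW^*$. Its sections are families $\omega(a,\xi)$ of $k$-forms on $W$. We give $\mathscr K_\bullet$ the differential $\iota=i_{\xi w}$. Finally, for a smooth family $(\omega_h)$ on $\Lambda_0$ put
\[
\operatorname{res}(\omega)(a,\xi)=\big(a^*\omega_{age^\xi a^{-1}}\big)\big|_{W^\xi}.
\]

\begin{proposition}\label{prop:model}
The following hold on an invariant neighborhood of the orbit of $(g,p)$.
\begin{enumerate}
\item The map $[a,\xi,w]\mapsto(age^\xi a^{-1},aw)$ embeds $\Sigma$ in $G\times M$, and $\Lambda_0$ is the image of $\{\xi w=0\}$.
\item The complexes $\mathscr C_\bullet$ and $\mathscr K_\bullet$ are connected by $G$-equivariant $\Ci_{G\times M}$-linear quasi-isomorphisms. Under them, $\operatorname{res}\circ\Phi$ becomes $\omega\mapsto\omega(a,\xi)|_{W^\xi}$, up to a nonzero constant in each degree.
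\item The map $\operatorname{res}$ is injective on horizontal families.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a $K$-invariant complement $\fm$ to $\fg_p$ in $\fg$. Then $(m,n)\mapsto e^mn$ identifies a ball $B\subset\fm\oplus N$ with a neighborhood of $p$, and $K$ acts linearly in this chart. The map $(m,k)\mapsto e^mk$ parametrizes a neighborhood of $K$ in $G$, and $ge^\xi$ with $\xi\in\fh$ small is a slice at $g$ for conjugation in $K$. Hence
\begin{equation}\label{eq:tube}
G\times_H(\fm\times\fh\times N)\to G\times M,\qquad[a,m,\xi,n]\mapsto(ae^mge^\xi a^{-1},an),
\end{equation}
is a diffeomorphism near the zero section.

At the point $[a,m,\xi,n]$, translate the variables $x_1,\dots,x_k$ by $a^{-1}$ and apply Lemma \ref{lem:koszul} in the chart $B$. The maps of that lemma commute with linear changes of chart, so they are well defined and $G$-equivariant. They connect $\mathscr C_\bullet$ with the Koszul complex of
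\[
(0,n)-(m,ge^\xi n)=\big(-m,\ (1-ge^\xi)w',\ (1-e^\xi)w\big).
\]
Here $n=w'+w$, with $w\in W$ and $w'\perp W$. Under this identification, $\Phi$ is $k!$ times restriction of forms.

For small $\xi$ the operator $1-ge^\xi$ is invertible on $W^\perp$. So the first two components are coordinates transverse to $\Sigma=\{m=0,\,w'=0\}$, and their Koszul complex resolves $\Ci_\Sigma$. Restriction to $\Sigma$ and to $\bigwedge W^*$ is therefore a quasi-isomorphism onto the Koszul complex of $(1-e^\xi)w$. Now $1-e^\xi=u(\xi)\xi$, where $u(\xi)=-\int_0^1e^{t\xi}dt$ is invertible and equals $-1$ on $W^\xi$. Applying $u(\xi)^*$ in the fibers turns the differential into $\iota$. This proves (1) and (2).

For $h=ge^\xi$ and $w\in W^\xi$ we have $T_wM^h=\fm^h\oplus W^\xi$. The first summand consists of vectors $\eta_M(w)$ with $\eta\in\fg^h$. Translating by $a$ gives (3).
\end{proof}

\section{The case of toral isotropy}

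\subsection{Commuting rotations}
Let $\fa$ be a real vector space and let $\alpha_1,\dots,\alpha_n\in\fa^*$ be arbitrary. Let $\xi\in\fa$ act on $W=W_0\oplus\C^n$ by zero on $W_0$ and by $\sqrt{-1}\,\alpha_j(\xi)$ on the coordinate $z_j$. Let $\cD$ be the space of germs, at $u=0$, $\xi=0$, $w=0$, of smooth families $\omega(u,\xi)$ of forms on $W$. Here $u$ is an additional Euclidean parameter.

\begin{lemma}\label{lem:torus}
Restriction to the subspaces $W^\xi$ identifies the homology of $(\cD,\iota)$ with the space of those restricted families that are annihilated by $i_{\eta w}$ for all $\eta\in\fa$. In particular, a function germ vanishing on $\{\xi w=0\}$ lies in the ideal generated by the components of $\xi w$.
\end{lemma}

\begin{proof}
Let $\iota_j$ be contraction with $\sqrt{-1}(z_j\partial_{z_j}-\bar z_j\partial_{\bar z_j})$, so that $\iota=\sum_j\alpha_j(\xi)\iota_j$. Let $\pi_j$ be pullback by the projection that sets $z_j=0$. The $\pi_j$ are commuting idempotents. They commute with all $\iota_i$, and $\iota_j\pi_j=0$. Thus $\cD$ is the direct sum of the subcomplexes
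\[
\cD_I=\prod_{j\in I}(1-\pi_j)\prod_{j\notin I}\pi_j\,\cD,\qquad I\subset\{1,\dots,n\}.
\]
Put $\fa_I=\bigcap_{j\in I}\ker\alpha_j$. Restriction to $W^\xi$ amounts to applying the $\pi_j$ with $\alpha_j(\xi)\ne0$. On $\cD_I$ this is the identity if $\xi\in\fa_I$, and zero otherwise. So it suffices to show that restriction to $\xi\in\fa_I$ identifies $H(\cD_I,\iota)$ with the joint kernel of the $i_{\eta w}$ in $\cD_I|_{\fa_I}$.

Let $j\in I$. Let $\phi_{j,t}$ multiply $z_j$ by $t$, and let $L_j$ be the Lie derivative along $z_j\partial_{z_j}+\bar z_j\partial_{\bar z_j}$. Since $\pi_j=0$ on $\cD_I$, the operator $L_j$ is invertible there, with inverse $\int_0^1\phi_{j,t}^*\,dt/t$. Let $\partial_j,\bar\partial_j$ be the Dolbeault operators in $z_j$, and put
\[
s_j=\sqrt{-1}\,(\bar\partial_j-\partial_j)L_j^{-1}.
\]
Cartan's formula gives the graded commutators $[s_j,\iota_i]=\delta_{ij}$ and $[s_i,s_j]=0$ on $\cD_I$, for $i,j\in I$.

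Choose $J\subset I$ such that $(\alpha_j)_{j\in J}$ is a basis of the span of $(\alpha_i)_{i\in I}$. Choose $\eta_j\in\fa$ with $\alpha_l(\eta_j)=\delta_{lj}$ for $l,j\in J$. Put $t_j=\alpha_j(\xi)$ and $\kappa_j=i_{\eta_jw}$. On $\cD_I$ the $\kappa_j$ span all the operators $i_{\eta w}$, and
\[
\iota=\sum_{j\in J}t_j\kappa_j,\qquad[\kappa_j,\kappa_l]=[s_j,s_l]=0,\qquad[s_j,\kappa_l]=\delta_{jl}\qquad(j,l\in J).
\]
These are the canonical anticommutation relations. Hence
\[
\cD_I=\textstyle\bigwedge(s_j:j\in J)\otimes Z,\qquad Z=\bigcap_{j\in J}\ker\kappa_j,
\]
with $\kappa_j$ acting as $\partial/\partial s_j$. So $(\cD_I,\iota)$ is the Koszul complex of the $t_j$ on $Z$.

The $t_j$ are part of a coordinate system on $\fa$, and the equations defining $Z$ do not involve $\xi$. By Hadamard's lemma, the $t_j$ form a regular sequence on $Z$ with quotient $Z|_{\fa_I}$. This quotient is the required joint kernel.
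\end{proof}

\subsection{Proof of the conjecture}

\begin{theorem}\label{thm:toral}
The map $\Phi:\mathscr H_\bullet\to\Ohr^\bullet$ is bijective at every $(g,p)\in\Lambda_0$ at which $[\fh,\fh]$ acts trivially on $W$. In particular, if $[\fg_p,\fg_p]$ acts trivially on the normal space for every $p\in M$, then both versions of Brylinski's conjecture hold for $M$.
\end{theorem}

\begin{proof}
The action of $\fh$ on $W$ has the form considered in Lemma \ref{lem:torus}, with $\fa=\fh$. Take for $u$ local coordinates on $G/H$.

The center of $\fh$ centralizes $ge^\xi$, and it has the same image in $\operatorname{End}(W)$ as $\fh$. So $\operatorname{res}$ maps horizontal families to families annihilated by all $i_{\eta w}$ with $\eta\in\fh$. By Proposition \ref{prop:model}(2) and Lemma \ref{lem:torus}, $\operatorname{res}\circ\Phi$ is a bijection onto that space. Since $\operatorname{res}$ is injective, $\Phi$ is bijective.
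\end{proof}

The next statement shows that the theorem also holds for Grauert--Grothendieck forms.

\begin{proposition}\label{prop:theta}
If $[\fh,\fh]$ acts trivially on $W$, then $\Theta$ is injective on germs of horizontal forms at $(g,p)$. If $\fh$ is abelian, it is injective on all germs at $(g,p)$.
\end{proposition}

\begin{proof}
Trivialize $TM$ near $(g,p)$ by means of \eqref{eq:tube} and the chart $B$. A point of $\Lambda_0$ then acts on its tangent space as $ge^\xi$ acts on $\fm\oplus N$. Put $E=N$ in the first case and $E=\fm\oplus N$ in the second. We must show that $\omega\in\mathcal I$ whenever $\omega$ takes values in $\bigwedge E^*$ along $\Lambda_0$ and $\Theta[\omega]=0$.

The functions $f(x)-f(hx)$ vanish on $\Lambda_0$. Hence $\mathcal I$ contains $(1-(ge^\xi)^*)\theta$ for every covector $\theta$. In particular it contains the covectors that annihilate the $g$-fixed subspace. Let $e_j$ be a basis of $(E^g)^*\otimes\C$ consisting of $\fh$-weight vectors, with weights $\sqrt{-1}\beta_j$. Then $\beta_j(\xi)e_j\in\mathcal I$, and modulo $\mathcal I$ we can write $\omega=\sum_Sf_Se_S$ with $e_S=\bigwedge_{j\in S}e_j$.

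The $e_j$ with $\beta_j(\xi)=0$ restrict to a basis of covectors on the $\xi$-fixed subspace of $E^g$, and the others restrict to zero. So $f_S$ vanishes at the points of $\Lambda_0$ where $\xi\in\fa:=\bigcap_{j\in S}\ker\beta_j$. By Lemma \ref{lem:torus} for this $\fa$ and Hadamard's lemma, $f_S|_\Sigma$ lies in the ideal generated by the components of $\xi w$ and the $\beta_j$ with $j\in S$. Thus $f_Se_S\in\mathcal I$.
\end{proof}

\begin{remark}
It is conjectured in \cite[Rem.~4.2]{PPT} that $\Theta$ is always bijective. By the proposition, this is true if $G^0$ is a torus. It is false for $M=SU(3)/SU(2)$. There the functions $f(x)-f(hx)$ cut out $\Lambda_0$ transversally. So near $(1,p)$ the Grauert--Grothendieck $1$-forms are the cokernel of $\xi\in\mathfrak{su}(2)$ on the dual of $\fm=\R\oplus\C^2$. Let $\ell\neq0$ be a real linear function of $\xi$, and let $e\ne0$ be a covector on $\C^2$. Then $\Theta[\ell e]=0$. If $[\ell e]$ were zero, the linear terms would give $\ell(\xi)e=\xi^*e'$ for a constant covector $e'$. This is impossible, because every nonzero $\xi\in\ker\ell$ is invertible on $\C^2$.
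\end{remark}

By \cite[Thm.~2.3 and Prop.~3.5]{PPT}, the Hochschild homology of a proper Lie groupoid $\mathsf G$ is the space of sections of a sheaf on its orbit space. The stalk at the orbit of $x$ is $\varinjlim_VHH_\bullet(\Ci(V)\rtimes\mathsf G_x)$, where $V$ runs over the balls about $0$ in the normal space $N_x$. So every result on compact group actions applies to these stalks. For instance:

\begin{corollary}\label{cor:groupoid}
If the identity component of $\mathsf G_x$ acts on $N_x$ through a torus, this stalk is $\varinjlim_V\Obr^\bullet\big(\Lambda_0(\mathsf G_x\ltimes V)\big)$.\qed
\end{corollary}

\section{The nonabelian case}

\subsection{Triples of symmetric matrices}
Let $S$ be $SO(3)$ or $SU(2)$, with Lie algebra $\fs=\mathfrak{so}(3)$. It acts by conjugation on the space $\cQ$ of real traceless symmetric $3\times3$ matrices. Put $V=\cQ^3$, with points $v=(Q_1,Q_2,Q_3)$. We use two standard facts.
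\begin{enumerate}
\item[(a)] For a suitable norm, $\xi\neq0$ acts on $\cQ$ with the simple eigenvalues $0$, $\pm\sqrt{-1}|\xi|$, $\pm2\sqrt{-1}|\xi|$. So $\xi v=0$ implies that $\xi=0$ or that $Q_1,Q_2,Q_3$ lie on one line through $0$.
\item[(b)] The representation $\cQ\otimes\cQ$ contains $\R$ and $\cQ$ once each, and $S^2\fs\cong\R\oplus\cQ$.
\end{enumerate}
Consider the following invariant function and invariant relative $1$-form on $\fs\times V$:
\[
F=\sum_{\sigma\in S_3}\operatorname{sgn}(\sigma)\tr\big(\xi\,Q_{\sigma(1)}Q_{\sigma(2)}Q_{\sigma(3)}\big),\qquad\vartheta=|\xi|^2\tr(Q_1\,dQ_2).
\]

\begin{lemma}\label{lem:example}
\begin{enumerate}
\item $F$ vanishes on $\{\xi v=0\}$, but its germ at $0$ is not an $\iota$-boundary.
\item On $\{\xi v=0\}$ we have $i_{\eta v}\vartheta=0$ for all $\eta\in\fs$. But no germ of an invariant $\iota$-cycle has the same restrictions to the subspaces $V^\xi$ as $\vartheta$.
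\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $F$ is linear in $\xi$ and alternating in the $Q_i$, it vanishes on $\{\xi v=0\}$ by (a). It is not identically zero, since it equals $2$ at
\[
\xi=E_{12}-E_{21},\quad Q_1=E_{11}-E_{33},\quad Q_2=E_{22}-E_{33},\quad Q_3=E_{12}+E_{21}.
\]
Suppose that $F=\iota\omega$. By averaging, we may take $\omega$ invariant. The operator $\iota$ raises the degree in $\xi$ by one and preserves the degree in each pair $(Q_i,dQ_i)$. Passing to a homogeneous Taylor component, we may therefore assume that
\[
\omega=\tau_1(dQ_1,Q_2,Q_3)+\tau_2(Q_1,dQ_2,Q_3)+\tau_3(Q_1,Q_2,dQ_3),
\]
with invariant trilinear forms $\tau_i$ on $\cQ$. By (b), each $\tau_i$ is a multiple of the symmetric form $\tr(Q_1Q_2Q_3)$. So each of the three terms of $\iota\omega$, for instance $\tau_1([\xi,Q_1],Q_2,Q_3)$, is symmetric in two of the matrices. Antisymmetrizing gives $F=0$, a contradiction.

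(2) We have $i_{\eta v}\vartheta=|\xi|^2\tr(Q_1[\eta,Q_2])$. This vanishes if $\xi=0$ or if $Q_1$ and $Q_2$ are proportional, which proves the first claim.

Suppose that $\omega$ is an invariant cycle with the same restrictions as $\vartheta$. Both conditions are homogeneous under separate rescalings of $\xi,Q_1,Q_2,Q_3$. Passing to a Taylor component, we may assume that
\[
\omega=\beta(Q_1,dQ_2)+\beta'(dQ_1,Q_2),
\]
where $\beta,\beta'$ are invariant bilinear forms on $\cQ$ depending quadratically on $\xi$. By (b), every such form is $\tr\big(Q\,(a|\xi|^2+b\ad_\xi^2)Q'\big)$ for constants $a,b$. Now
\[
0=\iota\omega=(\beta-\beta')(Q_1,[\xi,Q_2]).
\]
By (a), the constants of $\beta-\beta'$ satisfy $a-b=a-4b=0$. Hence $\beta=\beta'$, and $\omega=d\big(\beta(Q_1,Q_2)\big)$ is closed on each $V^\xi$. But for $\xi\ne0$ the restriction of $\vartheta$ to $V^\xi\cong\R^3$ is a nonzero multiple of $q_1\,dq_2$, which is not closed.
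\end{proof}

\subsection{The groups for which the conjecture holds}

\begin{theorem}\label{thm:dichotomy}
With either notion of relative form, the following are equivalent.
\begin{enumerate}
\item $G^0$ is a torus.
\item The horizontal version of the conjecture holds for all $G$-manifolds.
\item The basic version holds for all $G$-manifolds.
\item $\Phi:HH_0(\Ci(M)\rtimes G)\to\Obr^0(\Lambda_0)$ is injective for all $M$.
\item $\Phi:HH_1(\Ci(M)\rtimes G)\to\Obr^1(\Lambda_0)$ is surjective for all $M$.
\end{enumerate}
If $G^0$ is not a torus, then \textup{(4)} and \textup{(5)} fail for one and the same $M$. For this $M$, the two spaces in \textup{(4)} are not isomorphic as $\Ci(M)^G$-modules.
\end{theorem}

\begin{proof}
Theorem \ref{thm:toral} and Proposition \ref{prop:theta} give (1)$\Rightarrow$(2). Further, (2) implies (3), and (3) implies (4) and (5).

Suppose that $G^0$ is not a torus. A root of $G^0$ gives a closed subgroup $S$ isomorphic to $SO(3)$ or $SU(2)$. Let $M=G\times_SV$ and $p=[1,0]$. At $(1,p)$ we have $H=S$ and $W=V$.

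Regard $F$ and $\vartheta$ as an invariant function and an invariant relative form on the tube \eqref{eq:tube}, independent of $m$ and with $\vartheta$ vanishing on $\fm$. Multiply both by an invariant cut-off function equal to $1$ near the orbit. By Proposition \ref{prop:model} and Lemma \ref{lem:example}, the first gives a class $c\ne0$ in $HH_0$ with $\Phi(c)=0$. The second gives a basic relative form, in both senses, that is not in the image of $\Phi$.

Off the zero section $G/S$, the isotropy algebras are isomorphic to proper subalgebras of $\fs$, hence abelian. By Theorem \ref{thm:toral}, $c$ vanishes there. So $\varphi c=0$ for every $\varphi\in\Ci(M)^G$ that vanishes near $G/S$. An element of $\Obr^0(\Lambda_0)$ with this property vanishes at all $(h,x)\in\Lambda_0$ with $x\notin G/S$. These points are dense in $\Lambda_0$, because every rotation fixes a nonzero element of $\cQ$. Such an element is therefore zero, and the two modules are not isomorphic.
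\end{proof}

\section{The general case}

The complexes $\mathscr C_\bullet(O)^G$, for $O\subset G\times M$ invariant and open, form a complex of modules over the sheaf of invariant smooth functions. By \eqref{eq:HH}, Hochschild homology is therefore the space of global sections of its homology sheaves $\mathscr{HH}_k$. These are fine sheaves on $\Lambda_0/G$. We compute their stalks, keeping the notation of Section \ref{sec:model}.

\subsection{From smooth to polynomial forms}
Let $\cE$ and $\cE_W$ be the rings of smooth germs at the origin of $\fh\times W$ and of $W$. Put $P=\C[\fh\times W]$ and $R=\C[W]^H$, and define
\[
\sH_k=H_k\Big(\big(P\otimes{\textstyle\bigwedge^\bullet}W^*\big)^H,\iota\Big)=\bigoplus_{q\ge0}\sH_k^q,
\]
where $q$ is the degree in $\xi$. Then $\sH_k$ is finitely generated over $P^H$, and each $\sH^q_k$ is finitely generated over $R$.

We use three classical theorems.
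\begin{itemize}
\item The ring $\cE$ is flat over $P$ \cite[Ch.~VI]{Ma}.
\item A smooth vector valued function lies in the image of a matrix of analytic functions if its Taylor series at every point does \cite[Ch.~VI]{Ma}.
\item For a compact linear group, smooth invariants are smooth functions of polynomial invariants \cite{Sch}, and smooth equivariant maps are generated over them by polynomial ones \cite{Po}.
\end{itemize}

\begin{proposition}\label{prop:smooth}
The stalk of $\mathscr{HH}_k$ at $[g,p]$ is $\cE^H\otimes_{P^H}\sH_k$. Its submodules $\Fil^q=\cE^H\otimes_{P^H}\sH_k^{\ge q}$ satisfy
\[
\Fil^q/\Fil^{q+1}\cong\cE_W^H\otimes_R\sH_k^q.
\]
A local section of $\mathscr{HH}_k$ whose germ at every point lies in $\bigcap_q\Fil^q$ is zero.
\end{proposition}

\begin{proof}
Let $L$ be a finitely generated $P$-module with a compatible locally finite $H$-action. Write $(\cE\otimes_PL)^H$ for the image of the averaging operator. By flatness, this is an exact functor of $L$. We claim that the natural map
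\begin{equation}\label{eq:basechange}
\cE^H\otimes_{P^H}L^H\longrightarrow(\cE\otimes_PL)^H
\end{equation}
is bijective. By \cite{Po} it is surjective when $L$ is the tensor product of $P$ with a representation, and hence for all $L$. In particular its target vanishes if $L^H=0$. This applies to the kernel and cokernel of $P\otimes_{P^H}L^H\to L$. So we may replace $L$ by $P\otimes_{P^H}L^H$, for which the claim is clear.

By Proposition \ref{prop:model}, the stalk is the homology of $(\cE\otimes\bigwedge^\bullet W^*)^H$. Exactness and \eqref{eq:basechange} give the first assertion.

If $A'\to A$ is an injection of finitely generated $P^H$-modules, the kernel of $P\otimes_{P^H}A'\to P\otimes_{P^H}A$ has no invariants. Hence $\cE^H$ is flat over $P^H$. Also $\cE^H\otimes_{P^H}R=\cE_W^H$, by \eqref{eq:basechange} for $L=\C[W]$. The second assertion follows.

The module of all polynomial $k$-cycles is generated over $P$ by elements of bounded degree in $\xi$. So a section as in the last assertion lies in $\mathfrak n_\lambda^l\mathscr H_{k,\lambda}$ for every $l$ and every point $\lambda\in G\times M$ over its domain, where $\mathfrak n_\lambda$ is the maximal ideal. This condition does not depend on a choice of model. Represent the section by a cycle in one model $\mathscr K_\bullet$. By Krull's intersection theorem, the Taylor series of this cycle at every point is an $\iota$-boundary. In a local trivialization $\iota$ is a polynomial matrix. By Malgrange's theorem the cycle is a boundary.
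\end{proof}

\subsection{Computation of the polynomial model}
Let $\mathfrak A$ be a set of representatives for the $H$-conjugacy classes of subalgebras $\fa\subset\fh$ that are maximal abelian in $\fh_w$ for some $w\in W$. This set is finite. For $\fa\in\mathfrak A$ put
\begin{equation}\label{eq:data}
\begin{gathered}
Y_\fa=\operatorname{Spec}\C[W^\fa]^{Z_H(\fa)},\qquad c_\fa=\tfrac12\big(\dim W/W^\fa-\dim\fh/\fh^\fa\big),\\
\varepsilon_\fa=\det\big(W/W^\fa\oplus\fh/\fh^\fa\big).
\end{gathered}
\end{equation}
Thus $c_\fa$ is an integer and $\varepsilon_\fa$ is a sign character of $N_H(\fa)$. The natural map $\nu_\fa:Y_\fa\to Y:=\operatorname{Spec}R$ is finite. With the complexes $\IO^\bullet$ recalled in Appendix \ref{app:hodge}, define finitely generated $R$-modules
\[
\mathsf I_k^q=\bigoplus_{\fa\in\mathfrak A}\ \bigoplus_{\substack{r,j\ge0\\ r+j+c_\fa=q}}\Big(\mathbb H^r\big(Y_\fa,\IO^{k+r}\big)\otimes S^j\fa^*\otimes\varepsilon_\fa\Big)^{N_H(\fa)}.
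\]

\begin{theorem}\label{thm:general}
The modules $\sH^q_k$ and $\mathsf I^q_k$ become isomorphic after localization at $0\in Y$. Consequently, the stalk of $\mathscr{HH}_k$ at $[g,p]$ satisfies
\[
\Fil^q/\Fil^{q+1}\cong\cE_W^H\otimes_R\mathsf I_k^q.
\]
\end{theorem}

The graded de Rham functor commutes with proper direct images, but the map $\pi:[W_\C/H_\C]\to Y$ is not proper. We therefore approximate it by projective maps, an idea used in \cite{MR,He}. The boundary is controlled by a duality argument of the kind used in \cite{KS}.

\begin{proof}
Fix integers $k\ge0$ and $q$, put $d=k+q$, and let $n$ be large. Choose an embedding $H_\C\subset SL_\ell(\C)$ such that $H_\C$ fixes a nonzero vector. Then $H'=H_\C\times\C^*$ is a closed subgroup of $GL_\ell(\C)$. It acts on $E=\operatorname{Mat}_\ell(\C)^n$ by left multiplication, and on $W_\C$ through $H_\C$. Put
\[
\overline U=\operatorname{Proj}\C[W_\C\times E]^{H_\C},
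\]
the grading being the degree in $E$. This is an irreducible variety with a projective morphism $f:\overline U\to Y$.

Let $\delta_i$ be the determinant of the $i$th matrix. Let $\widetilde U\subset W_\C\times E$ and $U\subset\overline U$ be the open sets where some $\delta_i$ is nonzero. Then $\widetilde U\to U$ is a principal $H'$-bundle, so $U$ is smooth. The $\delta_i$ form a regular sequence in $\C[W_\C\times E]$, and by the Reynolds operator also in the ring of invariants. So the complement of $\widetilde U$ and the boundary $Z=\overline U\setminus U$ have codimension at least $n$. We compute the $R$-module $H^q(U,\Omega^d_U)$ in two ways.

\emph{Step 1: the Cartan complex.} The cotangent sequence of the principal bundle shows that the pullback of $\Omega_U^d$ is resolved by
\[
\Omega^d_{\widetilde U}\xrightarrow{\iota}\fh'^*\otimes\Omega^{d-1}_{\widetilde U}\xrightarrow{\iota}\dots\xrightarrow{\iota}S^d\fh'^*\otimes\mathcal O_{\widetilde U}.
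\]
Since $H'$ is reductive, $H^q(U,\Omega^d_U)$ is the invariant part of the hypercohomology of this complex. In degrees at most $n-2$, the cohomology of its terms is the same on $\widetilde U$ as on the affine space $W_\C\times E$. So we may compute with invariant polynomial forms on $W_\C\times E$. Those invariant under $\C^*$ do not involve $E$, and the Lie algebra of $\C^*$ contributes a free polynomial variable. Therefore
\begin{equation}\label{eq:first}
H^q(U,\Omega_U^d)\cong\bigoplus_{i\ge0}\sH_k^{q-i}.
\end{equation}

\emph{Step 2: removing the boundary.} By (M2) and (M4) of Appendix \ref{app:hodge}, we have $\gr^F_{-d}\DR(\mathrm{IC}_{\overline U})\cong R\mathcal Hom(\mathcal G,\omega^\bullet_{\overline U})$ for a complex $\mathcal G$ in degrees $\le0$. The local cohomology of the dualizing complex along $Z$ lies in degrees $\ge-\dim Z$. Hence the local cohomology of $\IO^d_{\overline U}$ along $Z$ lies in degrees $\ge n-d$. For large $n$, this and (M3) give
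\[
H^q(U,\Omega^d_U)\cong\mathbb H^q(\overline U,\IO^d)\cong h^{d,q}(f_*\mathbb I_{\overline U}),
\]
where $h^{d,q}(\mathcal M)=\mathbb H^{d+q}(Y,\gr^F_{-d}\DR\mathcal M)$.

\emph{Step 3: passing to the stack.} By (M3), $f_*\mathbb I_{\overline U}$ is the sum of its shifted cohomology Hodge modules $\mathcal H^i[-i]$. Fix an embedding $Y\subset\C^m$. By (M2), only the terms with $i\le d+q+m$ contribute to $h^{d,q}$. This bound does not depend on $n$.

Let $i_Z$ be the inclusion of $Z$. The complex $i_Z^!\mathrm{IC}_{\overline U}$ lies in perverse degrees $\ge0$, hence in ordinary degrees $\ge-\dim Z$. So $i_Z^!\mathbb I_{\overline U}$ lies in ordinary degrees $\ge n$. Its direct image on $Y$ then lies in ordinary degrees $\geq n$, and therefore in perverse degrees $\ge n$. Thus $f_*\mathbb I_{\overline U}$ and $(f|_U)_*\Q_U$ have the same $\mathcal H^i$ for $i\le n-2$.

The same argument applies to the open subset $U$ of the smooth stack $[(W_\C\times E)/H']$. This stack is a vector bundle over $[W_\C/H_\C]\times B\C^*$. Hence
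\[
\mathcal H^i(f_*\mathbb I_{\overline U})\cong\mathcal H^i\Big(\bigoplus_{l\ge0}\pi_*\Q\,(-l)[-2l]\Big)\qquad(i\le n-2).
\]
Now insert Theorem \ref{thm:integrality}. By (M1) we have $h^{d,q}(\mathcal M(-s)[-2s])=h^{d-s,q-s}(\mathcal M)$. Applying (M3) to the finite maps $\nu_\fa$, we obtain
\begin{equation}\label{eq:second}
H^q(U,\Omega^d_U)\cong\bigoplus_{i\ge0}\mathsf I_k^{q-i}.
\end{equation}

\emph{Step 4: cancellation.} The right sides of \eqref{eq:first} and \eqref{eq:second} are finite sums. They are isomorphic for every $q\in\mathbb Z$, and they vanish for $q\ll0$. Finitely generated modules over a Noetherian local ring cancel from direct sums \cite{Ev}. Induction on $q$ proves the first assertion. The second follows from Proposition \ref{prop:smooth}, since elements of $R$ that are nonzero at $0$ are units of $\cE_W^H$.
\end{proof}

\subsection{The conjugation action}
We finish by showing that the hypothesis of Theorem \ref{thm:toral} is not necessary for the basic version. Let $W=\fh$ be the adjoint representation, let $\ft\subset\fh$ be a Cartan subalgebra, and put $\Gamma=N_H(\ft)/Z_H(\ft)$.

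The following lemma is the derived Harish-Chandra isomorphism conjectured in \cite{BFPRW}. Its degree zero part, and an analogue for groups, were obtained through Langlands duality in \cite{LNY}. We claim no priority for it, and derive it from Theorem \ref{thm:general}.

\begin{lemma}\label{lem:HC}
Restriction $\sH_k^q\to\mathsf T^q_k:=\big(S^q\ft^*\otimes\C[\ft]\otimes\bigwedge^k\ft^*\big)^\Gamma$ is bijective.
\end{lemma}

\begin{proof}
By taking invariants of $H/H^0$, we reduce to connected $H$. Then $R=\C[\ft]^\Gamma$, and $\mathsf T^q_k$ is free over $R$ by Chevalley's theorem. We have $\mathfrak A=\{\ft\}$, $Y_\ft=\ft_\C$, $c_\ft=0$ and $\varepsilon_\ft=1$, so $\mathsf I^q_k=\mathsf T^q_k$. As $\sH^q_k$ is a graded $R$-module, Theorem \ref{thm:general} shows that it is free of the same rank. Restriction is thus given by a square matrix over $R$. It suffices to prove that it is surjective outside a set of codimension two.

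The image of $\bigoplus_{k,q}\sH^q_k$ is a subalgebra. It contains $|\xi|^2$, and it contains $\varphi$, $\partial_\xi\varphi$, $d\varphi$ and $d\partial_\xi\varphi$ for every $\varphi\in R$, because $\iota d$ annihilates invariant functions.

Consider a point of $\ft_\C$ whose stabilizer is generated by one reflection, say $x_1\mapsto-x_1$ in orthonormal coordinates. After completion at this point, the chain rule allows us to take $\varphi=x_1^2,x_2,x_3,\dots$. So the completed image contains $x_1\xi_1$, $x_1dx_1$ and $\xi_1dx_1$. It contains $\xi_i$ and $dx_i$ for $i>1$, and hence also $\xi_1^2$. These elements generate the invariants of the reflection over the completion of $R$. At a point with trivial stabilizer, take $\varphi=x_1,x_2,\dots$ instead.
\end{proof}

\begin{theorem}\label{thm:conj}
Let a compact Lie group $G$ act on $M=G$ or $M=\fg$ by conjugation. Then $\Phi:HH_\bullet(\Ci(M)\rtimes G)\to\Obr^\bullet(\Lambda_0)$ is bijective.
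\end{theorem}

\begin{proof}
At every $(g,p)\in\Lambda_0$ we have $N=\fg_p$, and so $W=\fh$. Let $\rho$ be $\operatorname{res}$ followed by restriction to $\xi,w\in\ft$. It maps germs of basic relative forms to $\Gamma$-invariant germs of relative forms on $\ft\times\ft$.

The map $\rho$ is injective. Indeed, every $\xi$ is conjugate into $\ft$, and a basic form on the centralizer $\fh^\xi$ is determined by its restriction to $\ft$, since regular elements are dense. By Lemma \ref{lem:HC} and \cite{Sch,Po}, the map $\rho\Phi$ is surjective. Hence $\Phi$ is surjective on stalks, and so on global sections.

By Chevalley's theorem and \cite{Sch}, $\cE_W^H$ is the ring of $\Gamma$-invariant smooth germs on $\ft$. Now apply Proposition \ref{prop:smooth}, Lemma \ref{lem:HC}, and \eqref{eq:basechange} for $\Gamma$ acting on $\ft$. They show that the $q$th Taylor coefficient of $\rho\Phi$ in $\xi$ is injective on $\Fil^q/\Fil^{q+1}$. So if $\Phi(c)=0$, every germ of $c$ lies in $\bigcap_q\Fil^q$. Then $c=0$ by Proposition \ref{prop:smooth}.
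\end{proof}

\appendix

\section{Koszul resolutions with parameters}

Let $O$ be a manifold and let $x,y:O\to M$ be smooth maps. Give $\Ci(O\times M^\bullet)$ the bar differential whose first face inserts $x$ as the first variable, and whose last face inserts $y$ as the last variable.

\begin{lemma}\label{lem:koszul}
If $x$ and $y$ take values in disjoint open sets, this complex is contractible. If they take values in a convex coordinate domain $B\subset\R^e$, then the maps
\[
\Ci(O\times M^\bullet)\longrightarrow\Ci(O\times B^\bullet)\xleftarrow{\ \Psi\ }\big(\Ci(O)\otimes{\textstyle\bigwedge^\bullet}(\R^e)^*,\ i_{x-y}\big)
\]
are homotopy equivalences, where $\Psi\omega=\omega(x_1-x,\dots,x_k-x)$.
\end{lemma}

\begin{proof}
Let $B_1,B_2\subset M$ be open sets that are disjoint or both equal to $B$. First take $O=B_1\times B_2$, with $x,y$ the projections. Choose $\chi\in\Ci(B_1\times M)$ supported in $B_1\times B_1$ and equal to $1$ on the diagonal. Then
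\[
F\longmapsto\chi(x,x_1)\,F(x_1,\dots,x_{k+1},y)
\]
is a continuous contraction of the complex $\Ci(B_1\times M^\bullet\times B_2)$ augmented by $\Ci(B_1\cap B_2)$. So this complex is a split resolution by topologically free $\Ci(O)$-modules.

For $B_1=B_2=B$ the same is true of the other two complexes \cite{Co}, and both maps are chain maps over the identity of $\Ci(B)$. In either case, the comparison theorem for resolutions gives continuous $\Ci(O)$-linear homotopies. These persist after base change along any smooth map $O\to B_1\times B_2$.
\end{proof}

\section{Tools from Hodge theory}\label{app:hodge}

For an irreducible quasi-projective variety $X$, let $\mathrm{IC}_X$ be its intersection Hodge module. Put
\[
\mathbb I_X=\mathrm{IC}_X[-\dim X],\qquad\IO^d_X=\gr^F_{-d}\DR(\mathbb I_X)[d].
\]
The $\IO^d_X$ are the \emph{intersection Du Bois complexes}. They have coherent cohomology in nonnegative degrees, and they restrict to $\Omega^d$ on the smooth locus. We use the following results of Saito \cite{Sa1,Sa2}; see also \cite{KS,PP}.
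\begin{itemize}
\item[(M1)] $\gr^F_{-d}\DR(\mathcal M(-s))=\gr^F_{s-d}\DR(\mathcal M)$.
\item[(M2)] For a Hodge module on a subvariety of a smooth $m$-dimensional variety, $\gr^F_{-d}\DR$ lies in degrees $[-m,0]$.
\item[(M3)] The functor $\gr^F_{-d}\DR$ commutes with projective direct images. For projective $f$, the complex $f_*\mathbb I_X$ is the direct sum of its shifted cohomology Hodge modules.
\item[(M4)] $\gr^F_{-d}\DR(\mathrm{IC}_X)\cong R\mathcal Hom\big(\gr^F_{d-\dim X}\DR(\mathrm{IC}_X),\omega_X^\bullet\big)$.
\end{itemize}

We also need the following case of the cohomological integrality theorem for smooth symmetric stacks, \cite[Thm.~1.2.7]{BDIKP} and \cite[Thm.~1.3]{HK}.

\begin{theorem}\label{thm:integrality}
Let $W$ be a real representation of a compact Lie group $H$, and let $\pi:[W_\C/H_\C]\to Y$ be the quotient map. With the notation \eqref{eq:data}, there is an isomorphism of complexes of mixed Hodge modules
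\[
\pi_*\Q\cong\bigoplus_{\fa\in\mathfrak A}\bigoplus_{j\ge0}\big(\nu_{\fa*}\mathbb I_{Y_\fa}\otimes S^j\fa_\Q^*\otimes\varepsilon_\fa\big)^{N_H(\fa)}(-c_\fa-j)[-2c_\fa-2j].
\]
\end{theorem}

We explain how the cited statement specializes to this one. At a closed point with stabilizer $L$, the tangent space of the stack is $W_\C-\fh_\C+\mathfrak l$ as a representation of $L$. It is self-dual, so the stack is symmetric. The other hypotheses hold for all quotients of this kind.

The cited sum runs over conjugacy classes of subtori. The subtorus with Lie algebra $\fa$ has fixed stack $[W^\fa_\C/Z_H(\fa)_\C]$ and automorphism group $N_H(\fa)/Z_H(\fa)$. Its summand is nonzero exactly when a general closed orbit in $W_\C^\fa$ has isotropy algebra $\fa_\C$. Real points are Zariski dense and have closed orbits \cite{Bi}. So the condition says that $\fh^\fa\cap\fh_w=\fa$ for some $w\in W^\fa$, that is, that $\fa$ is maximal abelian in some $\fh_w$.

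The normalizing twists combine to half the difference of the dimensions of the two stacks, which is $c_\fa$. The sign in the cited theorem counts the weight hyperplanes in $\fa$ between a chamber and its translate. Each chamber orients $W/W^\fa\oplus\fh/\fh^\fa$, and this count compares the two orientations. So the sign is $\varepsilon_\fa$.

\end{document}
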